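# A monodromy theorem for q-multisums, with applications to colored Jones polynomials and linked partition ideals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every q-hypergeometric multisum satisfies a recurrence whose characteristic roots are roots of unity times powers of q. This settles two conjectures. The Garoufalidis–Vuong stability conjecture holds for every knot and every simple Lie algebra after a substitution $q\mapsto q^e$, and is false without it. In particular, the stable coefficients of all colored Jones polynomials are eventually quasi-polynomials. Andrews' conjecture on generating functions of linked partition ideals is false.

## 1. Introduction

Put $\mathbb K_e=\mathbb C((q^{1/e}))$ and $\mathbb K=\bigcup_e\mathbb K_e$. Write ord for the lowest exponent of $q$, with $\operatorname{ord}0=\infty$. Limits in $\mathbb K$ are $q$-adic. We write $r_n=O(q^{cn})$ if $\operatorname{ord}r_n-cn$ is bounded below. As usual, $(a;q)_m=\prod_{i=0}^{m-1}(1-aq^i)$ and $(q)_m=(q;q)_m$.

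### 1.1. The stability conjecture

Fix a zero-framed knot $K$, a simple Lie algebra $\mathfrak g$ and a dominant weight $\lambda$. Let $J_n(q)\in\mathbb Z[q^{\pm1}]$ be the invariant of $K$ colored by $V_{n\lambda}$, normalized to be $1$ on the unknot [Le]. Then $J_n(1)=1$.

Let $\mathcal P$ be the ring of integer-valued quasi-polynomials in $n$, and write $\hat f=q^{-\operatorname{ord}f}f$. A sequence $f_n\in\mathbb Z((q))$ is *c-stable* if there are $\Phi_j\in\mathcal P((q))$ such that, for every $k\ge0$,
$$\lim_{n\to\infty}q^{-k(n+1)}\Big(\hat f_n-\sum_{j=0}^k\Phi_j(n,q)\,q^{j(n+1)}\Big)=0.\tag{1}$$
Garoufalidis and Vuong conjectured that $(J_n)$ is always c-stable [GV, Conjecture 1.5].

Previous stability results concern special families:

- For $\mathfrak{sl}_2$, Armond [Ar] proved that the tail $\Phi_0$ exists for adequate knots. Garoufalidis and Lê [GL2] proved stability to all orders for alternating knots.
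- Garoufalidis and Vuong proved their conjecture for torus knots when $\mathfrak g$ has rank two.
- Lee and van der Veen [LV] found knots whose leading coefficient grows linearly in $n$, and left their c-stability open.

For arbitrary knots, the best result I know combines $q$-holonomicity, proved in [GL1] for $\mathfrak g\ne G_2$, with a theorem of Garoufalidis [G1]. It says that each coefficient of $\hat J_n$ eventually satisfies a linear recurrence with constant coefficients. This does not exclude growth like $2^n$.

**Theorem 1.**

(a) *For all $K,\mathfrak g,\lambda$ there is an $e\ge1$ such that $(J_n(q^e))$ is c-stable. For each $i$, the coefficient of $q^i$ in $\hat J_n(q)$ is a quasi-polynomial for large $n$. Its period and degree are bounded independently of $i$.*

(b) *For every $h\ge3$ there is a pretzel knot for which $(J_n(q^e))$ is not c-stable for any $e<h$. Here $\mathfrak g=\mathfrak{sl}_2$ and $\lambda$ is the fundamental weight.*

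So the conjecture as literally stated is false, and no rescaling that depends only on $\mathfrak g$ repairs it. It is true in full generality once the rescaling may depend on $K$ and $\lambda$.

### 1.2. Andrews' conjecture

Linked partition ideals [An, Ch. 8] formalize partitions defined by local gap conditions. Andrews conjectured (see [CL, Conjecture 1.1]) that the generating function $\sum_\pi z^{\#\pi}q^{|\pi|}$ of every linked partition ideal has the form
$$\sum_{k_1,\dots,k_r\ge0}\frac{(-1)^{L_1(k)}q^{Q(k)+L_2(k)}z^{L_3(k)}}{(q^{B_1};q^{A_1})_{k_1}\cdots(q^{B_r};q^{A_r})_{k_r}},\tag{2}$$
with $Q$ quadratic and the $L_i$ linear. We take all parameters rational, $L_1$ integral and $A_i>0$, and we require each coefficient of $z^n$ to converge. No positivity is assumed of $Q$ or $L_3$.

The conjecture is known for many ideals. These include those of Gordon, Göllnitz–Gordon and Kanade–Russell (see [CL]), and distinct parts without sequences [BMN]. I know of no earlier counterexample.

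**Theorem 2.** *Let $\mathscr I$ consist of the partitions in which no part occurs more than twice, and in which $k+1$ is not a part if $k$ occurs twice. Then $\mathscr I$ is a linked partition ideal. Its generating function is not of the form (2). It is not even a finite $\mathbb K[z^{\pm1}]$-linear combination of such series.*

### 1.3. The monodromy theorem

A *multisum* is a sequence
$$f_n=\sum_{\substack{k\in\mathbb Z^r\\ \ell_j(n,k)\ge0\ \forall j}}(-1)^{L(n,k)}q^{Q(n,k)}\prod_{j}(\eta_jq^{b_j};q^{a_j})_{\ell_j(n,k)}^{\epsilon_j}\qquad(n\ge0).\tag{3}$$
Here $L$ and the finitely many $\ell_j$ are affine with integer coefficients, and $Q$ is a rational polynomial of degree at most $2$. Further, $a_j\in\mathbb Q_{>0}$, $b_j\in\mathbb Q$ and $\eta_j,\epsilon_j\in\{\pm1\}$. The symbols with $\epsilon_j=-1$ must be nonzero for every length, and the sum must converge for each $n$.

Any linear inequality $\ell\ge0$, and hence any linear equation, can be imposed by inserting $(q)_\ell/(q)_\ell$. We impose $n\ge0$ in this way, so that $f_n=0$ for $n<0$.

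Let $\mathcal M$ be the $\mathbb K$-span of the multisums. It is closed under multiplication by $q^{\gamma n^2}$ for $\gamma\in\mathbb Q$, and under passing to arithmetic subsequences. Define operators by $(x^\alpha f)_n=q^{\alpha n}f_n$ and $(yf)_n=f_{n+1}$.

**Theorem 3.** *Every $f\in\mathcal M$ satisfies a finite relation*
$$b(y)f=\sum_i c_i\,x^{\alpha_i}y^{j_i}f,\qquad c_i\in\mathbb K,\quad \alpha_i\in\mathbb Q_{>0},\quad j_i\in\mathbb Z,\tag{4}$$
*where $b$ is a monic polynomial each of whose roots is a root of unity times a rational power of $q$.*

### 1.4. Sources of the ideas

Bringmann, Mahlburg and Nataraj [BMN] remove a staircase from their partitions to obtain a multisum. They then read off its asymptotics from the saddle-point equation of a potential made of dilogarithms and a quadratic form.

We use the special shape of such saddle-point equations as a constraint on all multisums. Cancellation obstructs a direct saddle-point analysis in this generality. However, at a $p$-th root of unity the saddle-point equations hold exactly for the $p$-th powers of the operators.

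Passing from $p$-th powers to monodromy follows Katz [Ka]. Extracting roots of unity from a valuation follows the treatment of the A-polynomial in [CCGLS]. Garoufalidis [G2] used rationality of exponents to obstruct ordinary multisums. Section 4 refines the expansions of [G1]. The straightening in Section 5 is modelled on [GLL], and the calculation in Section 6 on [LV].

## 2. Proof of Theorem 3

Let $R=\mathbb C[q^{\pm1}]$. A *quantum torus* is an $R$-algebra $\mathbb T$ with generators $t_1^{\pm1},\dots,t_N^{\pm1}$ and relations $t_it_j=q^{c_{ij}}t_jt_i$, where $(c_{ij})$ is an antisymmetric integer matrix. A subscript $\zeta$ denotes the image modulo $q-\zeta$.

### 2.1. Elimination and specialization

**Lemma 4.** *Let $I\subset\mathbb T$ be a left ideal. Let $\mathbb T'$ be the subalgebra generated by a subset of $\{t_1,t_1^{-1},\dots,t_N,t_N^{-1}\}$. Then $I_\zeta\cap\mathbb T'_\zeta=(I\cap\mathbb T')_\zeta$ for all but finitely many $\zeta\in\mathbb C^*$.*

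*Proof.* This is a Gröbner basis argument. Let $\mathbb A$ be the $R$-algebra on $2N$ generators that $q$-commute like the $t_i^{\pm1}$ and satisfy no other relations. It is free over $R$ on the ordered monomials, and it maps onto $\mathbb T$. Let $\tilde I$ be the preimage of $I$. Let $\mathbb A'$ be generated by the generators corresponding to those of $\mathbb T'$.

Order monomials lexicographically, with the generators outside $\mathbb A'$ largest. By Dickson's lemma there are $g_1,\dots,g_s\in\tilde I$ such that the leading monomial of every nonzero element of $\tilde I$ is divisible by that of some $g_i$. Let $c\in R$ be the product of the leading coefficients of the $g_i$. Division by the $g_i$ gives
$$\mathbb A[1/c]=\tilde I[1/c]\oplus B,$$
where $B$ is spanned by the monomials divisible by none of their leading monomials.

The projection $\rho$ onto $B$ is $R[1/c]$-linear. It preserves $\mathbb A'[1/c]$, because any $g_i$ whose leading monomial lies in $\mathbb A'$ lies in $\mathbb A'$ itself.

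Suppose $c(\zeta)\ne0$ and $a\in\mathbb A'$ maps into $I_\zeta$. Then $a\in\tilde I+(q-\zeta)\mathbb A$, so $\rho(a)\in(q-\zeta)B$. For large $m$, the element $(c/c(\zeta))^m(a-\rho(a))$ lies in $\tilde I\cap\mathbb A'$ and has the same specialization as $a$. The other inclusion is clear. ∎

### 2.2. The saddle-point equations at roots of unity

Theorem 3 is unaffected by replacing $q$ with a power of $q$. We may therefore assume that $a_j,b_j\in\mathbb Z$ and that $Q$ has integer coefficients, in each multisum occurring in $f$.

Let $\mathbb D$ be the $R$-algebra generated by $x$ and $y^{\pm1}$, with $yx=qxy$. Let $\operatorname{Ann}f\subset\mathbb D$ be the annihilator of $f$.

**Proposition 5.** *There is an $A\in\mathbb C[X,Y^{\pm1}]$ such that:*

(i) *every zero of $A(0,Y)$ in $\mathbb C^*$ is a root of unity;*

(ii) *$A(x^p,y^p)\in(\operatorname{Ann}f)_\zeta$ for all large primes $p$, where $\zeta=e^{2\pi i/p}$.*

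*Proof.* In Steps 1–3, $f$ is a single multisum (3).

**Step 1: relations for the summand.** Write $m=(m_0,\dots,m_r)=(n,k)$. Introduce independent integer variables $\nu_j$ and put
$$G(m,\nu)=(-1)^{L(m)}q^{Q(m)}\prod_j(\eta_jq^{b_j};q^{a_j})_{\nu_j}^{\epsilon_j},$$
with $G=0$ if some $\nu_j<0$. Let $x_i$ and $w_j$ multiply by $q^{m_i}$ and $q^{\nu_j}$. Let $y_i$ and $u_j$ shift $m_i$ and $\nu_j$ by $1$. These operators generate a quantum torus $\mathbb T$. Let $I\subset\mathbb T$ be the annihilator of $G$.

Increasing $m_i$ by $1$ multiplies $(-1)^L$ by a sign $\sigma_i$, and adds $c_i+\sum_hH_{ih}m_h$ to $Q$. Here $H$ is the Hessian of $Q$, so it is symmetric.

Let $p$ be an odd prime dividing no $a_j$, and put $\Pi_j=(\eta_jq^{b_j}w_j^{a_j};q^{a_j})_p$. Then $I$ contains
$$y_i^p-\sigma_i\,q^{pc_i+H_{ii}p(p-1)/2}\prod_hx_h^{pH_{ih}}.$$
It also contains
$$(qw_j;q)_p\,(u_j^p-\Pi_j)\quad\text{if }\epsilon_j=1,\qquad (qw_j;q)_p\,(\Pi_ju_j^p-1)\quad\text{if }\epsilon_j=-1.$$
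Indeed, the first factor vanishes for $-p\le\nu_j\le-1$, and the second factor kills $G$ at all other points.

Let $C$ be the commutative Laurent polynomial ring over $\mathbb C$ in $X_i,Y_i,W_j,U_j$. Sending each capital letter to the $p$-th power of the corresponding operator defines a homomorphism $\mathrm{Fr}$ from $C$ to the center of $\mathbb T_\zeta$. We have $(T;\zeta^a)_p=1-T^p$ when $p\nmid a$. Hence $\mathrm{Fr}(\mathfrak j)\subset I_\zeta$, where $\mathfrak j\subset C$ is the ideal generated by
$$Y_i-\sigma_i\prod_hX_h^{H_{ih}},\qquad (1-W_j)\big(U_j^{\epsilon_j}-1+\eta_jW_j^{a_j}\big).\tag{5}$$
This ideal does not depend on $p$.

**Step 2: summation.** Write $\ell_j(m)=\ell_j(0)+\sum_i\ell_{ji}m_i$, and put
$$y_i'=y_i\prod_ju_j^{\ell_{ji}},\qquad w_j'=w_j\prod_ix_i^{-\ell_{ji}}.$$
Define $Y_i',W_j'\in C$ in the same way, so that $\mathrm{Fr}(Y_i')=(y_i')^p$ and $\mathrm{Fr}(W_j')=(w_j')^p$. The saddle-point equations of (3) are the vanishing of (5) together with $W_j'=1$ and $Y_i'=1$ for $i\ge1$. The factors $1-W_j$ account for the boundary faces.

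The elements $x_i,y_i',w_j',u_j$ also present $\mathbb T$ as a quantum torus. They satisfy $y_i'x_i=qx_iy_i'$ and $u_jw_j'=qw_j'u_j$, and all other pairs commute. Let $\mathbb T'$ be generated by $x_0$, all $(y_i')^{\pm1}$ and all $(w_j')^{\pm1}$. Define $C'\subset C$ likewise. Note that $x_0^{-1}$ is not included.

There is a homomorphism $\pi:\mathbb T'\to\mathbb D$ given by
$$x_0\mapsto x,\qquad y_0'\mapsto y,\qquad y_i'\mapsto1\ \ (i\ge1),\qquad w_j'\mapsto q^{\ell_j(0)}.$$
The shifts $y_i'$ preserve the graph $\nu=\ell(m)$. Reindexing convergent sums therefore gives
$$\sum_k(PG)\big(n,k,\ell(n,k)\big)=(\pi(P)f)_n\qquad(P\in\mathbb T').$$
So $\pi(I\cap\mathbb T')\subset\operatorname{Ann}f$.

Define a surjection $\bar\pi:C'\to\mathbb C[X,Y^{\pm1}]$ by $X_0\mapsto X$ and $Y_0'\mapsto Y$, sending the other generators to $1$. Put $\mathfrak a=\bar\pi(\mathfrak j\cap C')$.

If $F\in\mathfrak j\cap C'$, then $\mathrm{Fr}(F)\in I_\zeta\cap\mathbb T'_\zeta$. For large $p$, Lemma 4 lifts this element to $I\cap\mathbb T'$. Applying $\pi$ shows that every $A\in\mathfrak a$ satisfies (ii).

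**Step 3: the dilogarithmic constraint.** The set $\{A(0,Y):A\in\mathfrak a\}$ is an ideal of $\mathbb C[Y^{\pm1}]$. Choose $A\in\mathfrak a$ so that $A(0,Y)$ generates it. Suppose $A(0,\theta)=0$ with $\theta\in\mathbb C^*$.

The homomorphism $\varphi:C'\to\mathbb C$ given by $F\mapsto\bar\pi(F)(0,\theta)$ kills $\mathfrak j\cap C'$. Since $C$ is noetherian, some product of primes containing $\mathfrak j$ lies in $\mathfrak j$. Hence there is a prime $\mathfrak p\supset\mathfrak j$ with $\mathfrak p\cap C'\subset\ker\varphi$.

Let $\mathbb F$ be the fraction field of $C/\mathfrak p$. By Chevalley's extension theorem, $\mathbb F$ has a valuation ring $\mathcal O$ containing the image of $C'$ whose maximal ideal $\mathfrak m$ contains the image of $\ker\varphi$. Thus
$$X_0\in\mathfrak m,\qquad Y_0'/\theta,\ \ Y_i'\ (i\ge1),\ \ W_j'\ \in\ 1+\mathfrak m.\tag{6}$$

Consider the $\mathbb Q$-vector space $V=(\mathbb F^*/(1+\mathfrak m))\otimes\mathbb Q$. Let $V_0$ be the subspace spanned by $\mathcal O^*$. In $\Lambda^2V$ we have
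$$X_0\wedge\theta=\sum_iX_i\wedge Y_i'+\sum_jW_j'\wedge U_j=\sum_iX_i\wedge Y_i+\sum_jW_j\wedge U_j=\sum_jW_j\wedge U_j.$$
The first equality uses (6). The second uses the definitions of $Y'$ and $W'$. The third uses (5) and the symmetry of $H$.

By (5), for each $j$ either $W_j=1$, or $W_j\wedge U_j$ is a rational multiple of $\xi\wedge(1-\xi)$ with $\xi=\eta_jW_j^{a_j}\ne0,1$. Every such element lies in $\Lambda^2V_0$:

- If $\xi$ or $1-\xi$ lies in $\mathfrak m$, the other is zero in $V$.
- If $\xi^{-1}\in\mathfrak m$, then $\xi$ and $1-\xi=-\xi(1-\xi^{-1})$ are equal in $V$.
- Otherwise both lie in $\mathcal O^*$.

So $X_0\wedge\theta\in\Lambda^2V_0$. Now $\theta\in V_0$, whereas $X_0\notin V_0$ because value groups are torsion-free. This forces $\theta=0$ in $V$. Some positive power of $\theta$ therefore lies in $\mathbb C\cap(1+\mathfrak m)=\{1\}$. This proves (i).

**Step 4: linear combinations.** Scalars in $\mathbb K$ commute with $\mathbb D$, so it remains to treat sums. Suppose $A_1,A_2$ work for $f^{(1)},f^{(2)}$. Then $A=A_1A_2$ works for both. Choose $P_i\in\operatorname{Ann}f^{(i)}$ specializing to $A(x^p,y^p)$.

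In the quantum torus on $x$, $y$ and a central generator $t$, consider the left ideal
$$I'=\{P(t):P(1)f^{(1)}=P(2)f^{(2)}=0\}.$$
It contains $(2-t)P_1+(t-1)P_2$, which specializes to $A(x^p,y^p)$. By Lemma 4, for large $p$ some element of $I'\cap\mathbb D$ has the same specialization. That element kills $f^{(1)}+f^{(2)}$. ∎

### 2.3. Conclusion of the proof

We use the theorem of Ihara, Serre and Tate [La]: an irreducible curve in $(\mathbb C^*)^2$ with infinitely many torsion points has an equation $q^ay^{a'}=\omega$, where $(a,a')\in\mathbb Z^2\setminus\{0\}$ and $\omega$ is a root of unity.

Let $\mathfrak B$ be the image of $\operatorname{Ann}f$ in $\mathbb D/x\mathbb D=\mathbb C[q^{\pm1},y^{\pm1}]$. It is an ideal, and $A(0,y^p)\in\mathfrak B_\zeta$ for large $p$. In particular $\mathfrak B\ne0$.

Let $b$ be the monic polynomial with $b(0)\ne0$ that generates $\mathfrak B\,\mathbb C(q)[y^{\pm1}]$. A nonzero $R$-multiple of $b$ lies in $\mathfrak B$, so a relation (4) holds with this $b$.

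Let $c\in\mathbb C[q,y]$ be irreducible, of positive degree in $y$, and a divisor of $b$ over $\mathbb C(q)$. By Gauss's lemma, $c$ divides every element of $\mathfrak B$. For large $p$, the polynomial $c(\zeta,y)$ has a root $\theta\ne0$. Then $A(0,\theta^p)=0$, so $\theta$ is a root of unity.

The curve $c=0$ therefore has infinitely many torsion points. It has an equation $q^ay^{a'}=\omega$, and $a'\ne0$ because $c$ involves $y$. So the roots of $b$ have the required form. ∎

## 3. Proof of Theorem 2

The set $\mathscr I$ is closed under deleting parts, and its defining conditions are invariant under translation. So it is a partition ideal of modulus $1$. Its members with all parts at most $1$ are $\emptyset$, $1$ and $1+1$. Each has span $1$. The first two link to all three, and $1+1$ links only to $\emptyset$. Thus $\mathscr I$ is a linked partition ideal in the sense of [An, CL].

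Let $\mathcal G(z)=\sum_n g_nz^n$ be its generating function. Conditioning on the number of ones gives
$$\mathcal G(z)=(1+zq)\,\mathcal G(zq)+z^2q^2\,\mathcal G(zq^2).$$
Hence $(1-q^n)g_n=q^ng_{n-1}+q^{2n-2}g_{n-2}$. Remove a staircase by setting $f_n=q^{-n^2/2}g_n$. Then $f_{-1}=0$, $f_0=1$, and
$$(1-q^n)f_n=q^{1/2}f_{n-1}+f_{n-2}\qquad(n\ge1).$$
It follows that $\operatorname{ord}f_n\ge0$, that $f_{2n}\equiv1\pmod{q^{1/2}}$, and that the sequence $(y^2-q^{1/2}y-1)f$ tends to $0$.

Suppose $\mathcal G$ were a linear combination of series (2). Extracting the coefficient of $z^n$ imposes a linear equation on $k$, so $f\in\mathcal M$. Since $\operatorname{ord}f_n\ge0$, Theorem 3 shows that $b(y)f$ tends to $0$.

The roots of $y^2-q^{1/2}y-1$ are $\pm1+\frac12q^{1/2}+\cdots$, which are not monomials. So this polynomial is coprime to $b$ in $\mathbb K[y]$. Bézout's identity now gives $f_n\to0$, contradicting $f_{2n}\equiv1$. ∎

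## 4. Asymptotic expansions of multisums

**Theorem 6.** *For each $f\in\mathcal M$ there is an $e\ge1$ with the following property. On each residue class modulo $e$, either $f_n=0$ for all large $n$, or there are $\gamma,\beta\in\mathbb Q$ and $\phi_j\in\mathbb K[n]$, with $\phi_0\ne0$, such that for every $k$*
$$f_n=q^{\gamma n^2+\beta n}\Big(\sum_{j=0}^{k-1}\phi_j(n)q^{jn/e}+O(q^{kn/e})\Big).$$

We first find the quadratic exponent.

**Lemma 7.** *If $f\in\mathcal M$ is not eventually zero, there is a $\gamma\in\mathbb Q$ such that $q^{-\gamma n^2}f_n=O(q^{cn})$ for some $c$, but not for all $c$.*

*Proof.* By (4), $f$ satisfies a recurrence $\sum_{j=0}^da_j(n)f_{n+j}=0$ with $a_0,a_d\ne0$. Each nonzero $a_j$ has $\operatorname{ord}a_j(n)=\alpha_jn+O(1)$ for large $n$, with $\alpha_j\in\mathbb Q$. Necessarily $d\ge1$.

The number $\mu_n=\min_{0\le j<d}\operatorname{ord}f_{n+j}$ is finite for large $n$. Solving the recurrence for its first and last terms gives $|\mu_{n+1}-\mu_n|=O(n)$. Hence $\gamma=\liminf n^{-2}\operatorname{ord}f_n$ is finite. Put $\rho(n)=\operatorname{ord}f_n-\gamma n^2$.

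Let $j_-\le j_+$ be the least and greatest indices minimizing $\alpha_j+2\gamma j$. Solve the recurrence for the term $j_+$, and then for the term $j_-$. This gives constants $C,\varepsilon>0$ such that the following hold for all large $n$:

- **(A)** For some $1\le i\le d$, either $\rho(n)\ge\rho(n-i)-C$ or $\rho(n)\ge\rho(n+i)+\varepsilon n$.
- **(B)** For some $1\le i\le d$, either $\rho(n)\ge\rho(n+i)-C$ or $\rho(n)\ge\rho(n-i)+\varepsilon n$.

*Lower bound.* Let $0<\eta\le\varepsilon/(4d)$. The function $\rho(n)+(C+1)n+\eta n^2$ tends to $\infty$, so it attains a minimum. At a large minimizer the first alternative in (A) is impossible. The second gives
$$\varepsilon n\le(C+1)d+\eta(2dn+d^2).$$
So the minimizer is bounded independently of $\eta$. Letting $\eta\to0$ shows that $\rho(n)+(C+1)n$ is bounded below.

*Upper bound.* Suppose $\rho(n)/n\to\infty$. For $M>C$, the function $\rho(n)-Mn$ attains a minimum. At a large minimizer the first alternative in (B) is impossible, and the second gives $n\le Md/\varepsilon$. So for all large $M$ and all $n\ge0$,
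$$\rho(n)\ge Mn-M^2d/\varepsilon+\min\rho.$$
Taking $M=\varepsilon n/(2d)$ gives $\liminf\rho(n)/n^2\ge\varepsilon/(4d)$. This contradicts the choice of $\gamma$.

*Rationality.* We have shown that $\kappa=\liminf\rho(n)/n$ is finite. If $j_-=j_+$, then for all large $n$ we would have $\rho(n)\ge\rho(n+i)+\varepsilon n$ for some $0<|i|\le d$. That would give $\kappa\ge\kappa+\varepsilon$. So $j_-<j_+$, and the equation $\alpha_{j_-}+2\gamma j_-=\alpha_{j_+}+2\gamma j_+$ shows that $\gamma\in\mathbb Q$. ∎

*Proof of Theorem 6.* Identify sequences that agree for large $n$. They form a vector space over the field $\mathbb L=\bigcup_D\mathbb K(x^{1/D})$. Define the *rank* of $f$ to be the dimension of the $\mathbb L$-span of the $y^jf$, $j\in\mathbb Z$. It is finite by (4). We use induction on the rank. Rank $0$ means that $f$ is eventually zero.

Otherwise take $\gamma$ from Lemma 7 and put $g_n=q^{-\gamma n^2}f_n$. Then $g\in\mathcal M$, and $g$ has the same rank as $f$. Apply Theorem 3 to $g$. Choose $e$ so that:

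- all $g_n$ and $c_i$ lie in $\mathbb K_e$;
- all $\alpha_i$ lie in $\frac1e\mathbb Z$;
- all roots of $b$ lie in $\Omega=\{\omega q^{j/e}:\omega^e=1,\ j\in\mathbb Z\}$.

Let $\mathcal E$ be the $\mathbb K_e$-span of the sequences $n^i\theta^n$ with $i\ge0$ and $\theta\in\Omega$. It is stable under $x^{1/e}$ and $y^{\pm1}$. Moreover $b(y)\mathcal E=\mathcal E$, and $\mathcal E$ contains every $\mathbb K_e$-valued sequence killed by $b(y)$.

We claim that $g\in\mathcal E+O(q^{cn})$ for every $c$. This holds for some $c$ by Lemma 7. If it holds for $c$, then (4) gives $b(y)g\in\mathcal E+O(q^{c'n})$ with $c'=c+1/e$.

Now let $r=O(q^{c'n})$ be $\mathbb K_e$-valued and let $\theta\in\Omega$. The equation $(y-\theta)s=r$ has a solution $s=O(q^{c'n})$, namely
$$s_n=\sum_{0\le i<n}\theta^{n-1-i}r_i\quad\text{if }\operatorname{ord}\theta\ge c',\qquad s_n=-\sum_{i\ge n}\theta^{n-1-i}r_i\quad\text{if }\operatorname{ord}\theta<c'.$$
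Applying this to each linear factor of $b$ gives $g\in\mathcal E+O(q^{c'n})$. The claim follows.

On a residue class modulo $e$, an element of $\mathcal E$ is a finite sum $\sum_j\phi_j(n)q^{jn/e}$ with $\phi_j\in\mathbb K_e[n]$. For nonzero $\phi\in\mathbb K_e[n]$, the value $\operatorname{ord}\phi(n)$ is constant for large $n$, since the lowest $q$-coefficient of $\phi$ is a nonzero complex polynomial. The approximations for different $c$ are therefore compatible, and they define an asymptotic expansion of $g$ on each class. On the classes where this expansion is nonzero, the theorem holds.

Call a sequence *flat* if it is $O(q^{cn})$ for all $c$. Flat sequences form a shift-stable $\mathbb L$-subspace. Suppose the expansion vanishes on the class $i$, so that $g'_m=g_{em+i}$ is flat.

Restriction to this class is semilinear for the automorphism $x^\alpha\mapsto q^{\alpha i}x^{\alpha e}$ of $\mathbb L$. So the restrictions of the $y^jg$ span a space of dimension at most $\operatorname{rank}g$. This space contains all shifts of $g'$, which are flat. It also contains a sequence that is not flat, because $g$ is not flat.

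Hence $\operatorname{rank}g'<\operatorname{rank}g$. Since $g'\in\mathcal M$, the induction hypothesis applies to it. Finally, take a common multiple of the finitely many moduli obtained. ∎

## 5. Proof of Theorem 1(a)

**Proposition 8.** *For all $K,\mathfrak g,\lambda$, including $\mathfrak g=G_2$, the sequence $(J_n)$ is a multisum.*

*Proof.* By a *term* we mean an expression like the summand of (3), together with linear constraints on its variables. Products of terms are terms.

Put $v=q^{1/2}$, $v_i=v^{(\alpha_i,\alpha_i)/2}$ and $V=V_{n\lambda}$. Let $1_\mu$ be the projection onto weight $\mu$, and put $\mu_i=\langle\mu,\alpha_i^\vee\rangle$. Let $E_i^{(a)},F_i^{(a)}$ be the divided powers of the Chevalley generators. They vanish on $V$ for $a>Cn$, where the integer $C$ depends only on $\mathfrak g$ and $\lambda$.

We use three standard facts; see [Ja, Chs. 7–8] and [Lu].

**(Q1)** The braiding of $V\otimes V$ and its inverse are each a composite of the flip, an operator $\sum_{\mu,\nu}v^{\pm(\mu,\nu)}1_\mu\otimes1_\nu$, and one factor for each positive root. These factors have the form
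$$\sum_{a\ge0}(\mp1)^av_i^{\mp a(a-1)/2}\prod_{s=1}^a(v_i^s-v_i^{-s})\;\,TF_i^{(a)}T^{-1}\otimes TE_i^{(a)}T^{-1}.$$
Here $T$ is a product of Lusztig's operators $T_j$, and both $T$ and $i$ depend only on the root.

**(Q2)** With $a,b,c\ge0$,
$$T_j1_\mu=\sum_{-a+b-c=\mu_j}(-1)^bv_j^{b-ac}E_j^{(a)}F_j^{(b)}E_j^{(c)}1_\mu,$$
$$T_j^{-1}1_\mu=\sum_{a-b+c=\mu_j}(-1)^bv_j^{ac-b}F_j^{(a)}E_j^{(b)}F_j^{(c)}1_\mu.$$

**(Q3)** $E_i$ commutes with $F_j$ for $i\ne j$, and
$$E_i^{(a)}F_i^{(b)}1_\mu=\sum_{0\le t\le\min(a,b)}{a-b+\mu_i\brack t}_{v_i}F_i^{(b-t)}E_i^{(a-t)}1_\mu.$$

The coefficients in (Q1) and (Q2) are terms. Those in (Q3) are sums of terms, because the $q$-binomial theorem gives, for every $m\in\mathbb Z$,
$${m\brack t}_v=\sum_{s=0}^t\frac{(-1)^sv^{\,s(s+1+2m-2t)-t(m-t)}}{(v^2;v^2)_s\,(v^2;v^2)_{t-s}}.$$

Write $K$ as the closure of a braid. The quantum trace of the braid operator over all strands but one is a scalar on $V$. This scalar is $J_n$ times a power of $v^{(n\lambda,n\lambda+2\varrho)}$, where $\varrho$ is the Weyl vector. The quantum trace is the ordinary trace with $\sum_\mu v^{\pm(2\varrho,\mu)}1_\mu$ inserted on each closed strand.

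Expand each crossing by (Q1) and (Q2). Each summand is a tensor product of operators followed by the permutation of the braid. That permutation is a single cycle, so the partial trace of the summand is the product of those operators in their order along the knot.

Apply this product to the highest weight vector. At each $1_\mu$ only one weight survives, and it is a linear function of $n$ and the exponents. Therefore
$$J_n=\sum_{0\le a_1,\dots,a_N\le Cn}c(n,a)\,\big\langle Z_1^{(a_1)}\cdots Z_N^{(a_N)}\big\rangle.$$
Here $c$ is a term, $Z_1\cdots Z_N$ is a word in the $E_i,F_i$ that does not depend on $n$, and $\langle\cdot\rangle$ is the diagonal matrix entry at the highest weight vector.

Use (Q3) to move every $E$ to the right of every $F$. This takes a fixed number of steps. Each step multiplies the coefficient by a term and adds at most two summation variables with finite ranges. The final matrix entry is $1$ if all remaining exponents vanish, and $0$ otherwise. That is a linear constraint, so we have a finite sum of the form (3). ∎

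Apply Theorem 6 to $J_n$, which is never zero. On each class modulo $e$, the value $\operatorname{ord}\phi_0(n)$ is eventually a constant $c$. So $\operatorname{ord}J_n=\gamma n^2+\beta n+c$ for large $n$ in the class.

Divide by this power of $q$ and substitute $q\mapsto q^e$. For every $k$ we obtain
$$\hat J_n(q^e)=\sum_{j=0}^k\Phi_j(n,q)\,q^{j(n+1)}+O(q^{(k+1)n}),\tag{7}$$
where each $\Phi_j$ is given on each class by a polynomial in $\mathbb K[n]$. This implies (1).

It remains to show that $\Phi_k\in\mathcal P((q))$. Assume this for all smaller indices. Then (7) shows that $\Phi_k(n,q)$ differs by $O(q^n)$ from a sequence in $\mathbb Z((q))$.

On a fixed class, the coefficient of $q^s$ in $\Phi_k$ is a complex polynomial in $n$. For large $n$ in the class, its value is an integer, and is zero if $s\notin\mathbb Z$. By finite differences, the same holds on the whole class. Thus $\Phi_k\in\mathcal P((q))$.

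The assertion about the coefficients of $\hat J_n(q)$ follows from the case $k=0$ of (7). ∎

## 6. Proof of Theorem 1(b)

Fix $h\ge3$ and a large integer $M$. Put
$$p_3=2M+1,\qquad p_2=2(h-1)M+1,\qquad p_1=-3p_3.$$
These numbers are odd, so the pretzel link $P(p_1,p_2,p_3)$ is a knot. We consider $n=hm$ with $m$ even and positive.

Write $[a]=(q^{a/2}-q^{-a/2})/(q^{1/2}-q^{-1/2})$ and $[a]!=[1]\cdots[a]$. Fuse the two strands of the $i$-th twist region to color $2a_i$, and evaluate the resulting theta and tetrahedral graphs [MV, LV]. For the appropriate chirality, and up to a power of $q$ depending on $n$, this gives
$$J_n=\frac1{[n+1]}\sum_a\frac{(-1)^\sigma\,\mathcal R(a)^2}{[\sigma+1]!}\prod_{i=1}^3q^{p_ia_i(a_i+1)/2}\,\frac{[2a_i+1]\,[n-a_i]!\,[\sigma-2a_i]!\,[a_i]!^2}{[n+a_i+1]!},$$
where $\sigma=a_1+a_2+a_3$ and
$$\mathcal R(a)=\sum_s\frac{(-1)^s[s+1]!}{[s-\sigma]!\,\prod_i[s-n-a_i]!\,[n+\sigma-a_i-s]!}.$$
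All sums range over the integers for which every factorial has a nonnegative argument.

**Reduction to one edge.** Expand $\mathcal R(a)^2$ as a sum over $s,s'$. Since $\operatorname{ord}[a]!=-a(a-1)/4$, each summand has order
$$\tau(a)+D(n,a,s,s'),\qquad \tau(a)=\tfrac12\sum_ip_ia_i(a_i+1),$$
where $D$ is a quadratic polynomial independent of the $p_i$.

Put $u=n-a_1\ge0$ and $w=a_2+a_3-a_1\ge0$. Then $s,s'\in[2n-u,\,2n-u+w]$. Call the summands with $u=w=0$ *edge summands*. They have $a=(n,k,l)$ with $k+l=n$, and $s=s'=2n$.

Compare any other summand with an edge summand as follows. Replace $a_1$ by $n$, and $s,s'$ by $2n$. This lowers $\tau$ by at least $\frac32p_3un$. Then adjust $a_2$ or $a_3$:

- If $w\le u$, increase $a_3$ by $u-w$. This raises $\tau$ by at most $p_3(u-w)n$.
- If $w>u$, decrease the larger of $a_2,a_3$ by $w-u$. That entry exceeded $n/2$, so this lowers $\tau$ by at least $\frac14p_3(w-u)n$.

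In both cases $\tau$ drops in total by at least $\frac14p_3n(u+w)$. Every variable lies in $[0,3n]$ and has moved by at most $u+w$. So $D$ changes by at most $C_0n(u+w)$, for an absolute constant $C_0$.

Choose $M$ with $p_3\ge4C_0+4$. Then every non-edge summand has order at least $n$ more than some edge summand.

**The edge.** The edge summand is
$$q^{\tau(a)}\,\frac{[2n+1]\,[n]!^2\,[2k+1]!\,[2l+1]!}{[n+1]\,[k]!\,[l]!\,[n+k+1]!\,[n+l+1]!}.$$
Up to a function of $n$, its order is
$$\tfrac{p_2-1}2\,k(k+1)+\tfrac{p_3-1}2\,l(l+1).$$
Write $k=m+j$ and $l=(h-1)m-j$. Up to a function of $n$, the order becomes
$$N(j)=M\big(hj^2+(h-2)j\big),$$
and $N(j)\ge2|j|$. After removing a common power of $q$, the edge summand is
$$q^{N(j)}\,\frac{(1-q^{2n+1})\,(q)_n^2\,(q)_{2k+1}\,(q)_{2l+1}}{(1-q^{n+1})\,(q)_k\,(q)_l\,(q)_{n+k+1}\,(q)_{n+l+1}}.$$

Substitute $(q)_a=(q)_\infty/(q^{a+1};q)_\infty$. The powers of $(q)_\infty$ cancel, and the fraction is congruent to $1-q^{k+1}/(1-q)$ modulo $q^{\min(2k,l)}$. Moreover $N(j)+\min(2k,l)\ge2m$.

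Extending the sum to all $j\in\mathbb Z$ changes nothing modulo $q^{2m}$. Neither do the non-edge summands, since $n\ge2m$. Hence
$$\hat J_{hm}(q)\equiv\Theta_0(q)-\frac{q^{m+1}}{1-q}\,\Theta_1(q)\pmod{q^{2m}},\qquad \Theta_i(q)=\sum_{j\in\mathbb Z}q^{N(j)+ij}.\tag{8}$$
Both $\Theta_0$ and $\Theta_1$ are power series with constant term $1$.

**Conclusion.** Suppose $(J_n(q^e))$ is c-stable. The case $k=0$ of (1) forces $\Phi_0(n,q)=\Theta_0(q^e)$ for all $n$ divisible by $2h$. This is because a quasi-polynomial that is eventually constant on a progression is constant on it.

The case $k=1$ of (1) then gives $\hat J_n(q^e)-\Theta_0(q^e)=O(q^n)$ along this progression. By (8), this difference has order exactly $e(m+1)$, while $n=hm$. Therefore $e\ge h$. ∎
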